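\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\newtheorem{priorResults}{Theorem}
\renewcommand{\thepriorResults}{\Alph{priorResults}}
\numberwithin{equation}{section}

\title[Endpoint Failure for Spherical Maximal Functions]{Endpoint Failure for Spherical Maximal Functions with Restricted Radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_E$ be the maximal average over spheres in $\mathbb R^n$ with radii in a set $E\subset[1,2]$. The covering numbers of $E$ determine the critical exponent $p$ of $M_E$, and decide whether the weak type $(p,p)$ inequality holds for radial functions. Seeger, Tao and Wright showed that the same condition decides the inequality for all functions if $E$ is suitably regular, and the case of arbitrary $E$ has remained open. We show that the condition is not sufficient whenever $p\geq \frac{2n}{n+1}$, that is, for $n=2$, $\frac43\leq p<2$, and for $n=3$, $p=\frac32$. For instance, the circular maximal function over a middle-half Cantor set is not of weak type $(\frac32,\frac32)$. In higher dimensions, sufficiency would imply a power law in Buffon's needle problem for all rational product Cantor sets. We also prove a conjecture of Lacey on weighted inequalities for the lacunary maximal function.
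\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$, and let $\sigma$ be the rotation invariant probability measure on $\mathbb S^{n-1}$. For a set of radii $E$ and a continuous function $f$ on $\mathbb R^n$, put
\begin{equation*}
A_tf(x)=\int_{\mathbb S^{n-1}}f(x-t\omega)\,d\sigma(\omega),\qquad M_Ef=\sup_{t\in E}|A_tf|.
\end{equation*}
When all radii are allowed, this is the maximal function of Stein \cite{S76} and Bourgain \cite{B86}. Lacey \cite{L} proved sparse bounds for the full and the lacunary operators, and proposed doing the same for general $E$. That was carried out in \cite{AHRS}. For general $E$, however, a more basic question is unresolved: \emph{for which $E$ is $M_E$ bounded, or of weak type, on a given $L^p$?} There is a long-standing candidate for the answer. We show that it is wrong in dimensions two and three.

\medskip

We take $E\subset[1,2]$, and write $N(E,\delta)$ for the least number of intervals of length $\delta\leq\frac12$ that cover $E$. Apart from one exponent, the question was answered by Seeger, Wainger and Wright.

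\begin{priorResults}\cite{SWW1}
If $E$ has upper Minkowski dimension $\beta$, then $M_E$ is bounded on $L^p(\mathbb R^n)$ for $p>1+\frac{\beta}{n-1}$, and unbounded for $p<1+\frac\beta{n-1}$.
\end{priorResults}

At the endpoint, the relevant covering condition is
\begin{equation}\label{e:C}
N(E,\delta)\lesssim
\begin{cases}
\delta^{-(n-1)(p-1)}, & 1<p<\frac n{n-1},\\[2pt]
\delta^{-1}(\log\frac1\delta)^{-\frac1{n-1}}, & p=\frac n{n-1},\ n\geq3.
\end{cases}
\end{equation}

\begin{priorResults}\label{t:radial}\cite{SWW2}
For $n$ and $p$ as in \eqref{e:C}, the operator $M_E$ is of weak type $(p,p)$ on radial functions if and only if \eqref{e:C} holds.
\end{priorResults}

So \eqref{e:C} is necessary for the weak type inequality. For $p<\frac n{n-1}$ it is sufficient for the restricted weak type inequality, by the interpolation argument of Bourgain \cite{B85}. Seeger, Tao and Wright \cite{STW} proved that it is sufficient for the weak type inequality under a regularity hypothesis on $E$. Their hypothesis allows convex sequences such as $\{1+k^{-a}:k\geq1\}$. The general case was left open.

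\begin{problem}\label{q}
Does \eqref{e:C} imply that $M_E$ is of weak type $(p,p)$? Equivalently, is it enough to test the inequality on radial functions?
\end{problem}

See \cite{RS,FLLRS} for recent accounts. The case $n=p=2$ is excluded from \eqref{e:C} because Besicovitch sets are known to create a further obstruction there \cite{STW}. We know of no earlier counterexample with $1<p<2$.

Our main result answers Problem~\ref{q} in the negative for every pair $(n,p)$ in \eqref{e:C} with $p\geq\frac{2n}{n+1}$.

\begin{theorem}\label{t:main}
In each of these cases there is a compact set $E\subset[1,2]$ with the stated covering numbers, such that $M_E$ is not of weak type $(p,p)$ on $\mathbb R^n$.
\begin{enumerate}
\item $n=2$, $\frac43\leq p<2$, and $N(E,\delta)\lesssim\delta^{-(p-1)}(\log\frac1\delta)^{-\frac{3p-4}2}$.
\item $n=3$, $p=\frac32$, and $N(E,\delta)\lesssim\delta^{-1}(\log\frac1\delta)^{-\frac12}$.
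\end{enumerate}
\end{theorem}

In the plane, for $p>\frac43$, the failure thus survives a logarithmic strengthening of \eqref{e:C}. In that range it also occurs for standard Cantor sets. For $0<\beta<1$, let
\begin{gather*}
D_\beta=\bigl\{j\geq1:\lceil(1-\beta)j\rceil>\lceil(1-\beta)(j-1)\rceil\bigr\},\\
E_\beta=\Bigl\{1+\sum_{j\geq1,\ j\notin D_\beta}\varepsilon_j2^{-j}:\varepsilon_j\in\{0,1\}\Bigr\}.
\end{gather*}
Then $N(E_\beta,\delta)\simeq\delta^{-\beta}$. The set $E_{1/2}=\{1+\sum_i\varepsilon_i4^{-i}\}$ is an affine copy of the middle-half Cantor set.

\begin{theorem}\label{t:cantor}
Let $n=2$, $0<\beta<1$ and $p=1+\beta$. If $\frac1p+\frac1q<\frac32$, then $M_{E_\beta}$ does not map the Lorentz space $L^{p,q}$ to $L^{p,\infty}$. In particular, it is not of weak type $(p,p)$ if $\beta>\frac13$.
\end{theorem}

As $\beta\to1$, the excluded range of $q$ approaches all of $q>1$, while $q=1$ is Bourgain's restricted weak type inequality. There is also a consequence for differentiation.

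\begin{corollary}\label{c:div}
Let $n,p$ be as in Theorem~\ref{t:main}. There are radii $r_k\downarrow0$, with the sets $\{2^ir_k:k\geq1\}\cap[1,2)$ satisfying \eqref{e:C} uniformly in $i$, and a nonnegative $f\in L^p(\mathbb R^n)$, such that $\limsup_kA_{r_k}f=\infty$ almost everywhere.
\end{corollary}

The examples come from binary expansions. Divide the digits into two classes. One class builds the set of radii $E$, and the other builds a Cantor set $K$ on a line, so that $E+K$ is an interval. Every point of that interval is then the center of a sphere which has its radius in $E$ and meets $K$. Such a sphere meets the neighborhoods of $K$ at all scales at once. For centers at an angle $\theta$ from the line, the exact tiling is lost, but only at the rate $1-\cos\theta$ per digit of $K$. So about $\theta^{-2}$ scales can be used together. Confining the centers to this small angle has a cost, which we reduce by thickening $K$ with plates rather than balls. The net gain, in the dual form of the inequality, is
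\begin{equation}\label{e:gain}
\theta^{-2}\cdot\theta^{(n-1)(p'-2)}.
\end{equation}
This is unbounded for $p>\frac{2n}{n+1}$. At $p=\frac{2n}{n+1}$ it is a constant. In that case we show that the constant can be gained again and again, by very small perturbations of the radii.

The sum over scales is modeled on Stein's example \cite{S76}, and the plates are those of the Knapp example. Directions in which a self-similar set projects onto an interval are familiar from Kenyon \cite{K}, and lower bounds for the projections of the four-corner Cantor set are the subject of Bateman and Volberg \cite{BV}.

We do not settle Problem~\ref{q} for $p<\frac{2n}{n+1}$, a range which includes every case with $n\geq4$. Proposition~\ref{p:favard} shows that a positive answer there would have strong consequences for Buffon's needle problem.

\bigskip
The geometric construction is in \S\ref{s:basic}. Theorem~\ref{t:cantor} follows quickly, in \S\ref{s:cantor}. The perturbation argument, which gives Theorem~\ref{t:main} and Corollary~\ref{c:div}, is in \S\ref{s:critical}. The last section contains complements, among them a short proof of the conjecture on weighted inequalities from \cite{L}.

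\section{The Basic Construction}\label{s:basic}

Write $x=(x',x_n)$, and let $e_n$ be the last coordinate vector. Implied constants depend only on the dimension and the exponents. Our test functions are positive combinations of indicators of bounded open sets. Inequalities for $M_E$ extend to these by monotone convergence.

Fix an integer $k_n\geq2$ with $(1+2^{-k_n})^{n-1}\leq2$. The data of the construction are a radius $\tau\in[1,2]$, integers $l>k\geq k_n$, a set of digits $D\subset\{k+1,\dots,l\}$, and an angle $0<\theta\leq\frac14$ such that
\begin{equation}\label{e:theta}
16\,\theta^2\,\#D\leq1.
\end{equation}
The digits outside $D$ define a set of radii $R$, and the digits in $D$ define sets of shifts $K_j$:
\begin{equation*}
R=\Bigl\{\tau+\sum_{k<i\leq l,\ i\notin D}\varepsilon_i2^{-i}\Bigr\},\qquad
K_j=\Bigl\{\sum_{i\leq j,\ i\in D}\varepsilon_i2^{-i}\Bigr\},
\end{equation*}
where the $\varepsilon_i$ range over $\{0,1\}$. The centers of the spheres will lie in the piece of shell
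\begin{equation*}
B=\{\rho\omega:\ \tau\leq\rho<\tau+2^{-k},\ \omega\in\mathbb S^{n-1},\ |\omega-e_n|<\theta\}.
\end{equation*}
The test functions will be supported on the unions of plates
\begin{equation*}
F_j=\bigcup_{\kappa\in K_j}\{y:\ |y_n-\kappa|<5\cdot2^{-j},\ |y'|<2^{1-j}/\theta\},\qquad k<j\leq l.
\end{equation*}
Their measures satisfy
\begin{equation}\label{e:sizes}
|B|\simeq2^{-k}\theta^{n-1},\qquad |F_j|\lesssim\#K_j\cdot2^{-jn}\theta^{1-n}.
\end{equation}

The point of the next lemma is that a single radius works for all $j$.

\begin{lemma}\label{l:basic}
There are a set $G\subset B$ with $|G|\geq\frac12|B|$, and a function $s:G\to R$ with semialgebraic level sets, such that
\begin{equation}\label{e:basic}
A_{s(x)}\mathbf 1_{F_j}(x)\gtrsim(2^{-j}/\theta)^{n-1}
\end{equation}
for all $x\in G$, and all $k<j\leq l$ with $2^{-j}\leq\theta^2$.
\end{lemma}

\begin{proof}
Let $x=\rho\omega\in B$ and $0\leq\kappa\leq2^{-k}$, and let $\nu$ be the unit vector in the direction of $x-\kappa e_n$. We have $|x-\kappa e_n|\geq\frac34\rho$, $|x'|\leq\rho\theta$ and $x_n>\kappa$. Hence $|\nu'|\leq2\theta$ and $\nu_n\geq1-4\theta^2$, so that $|\nu-e_n|\leq3\theta$. The derivatives of the distance satisfy
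\begin{align}
\label{e:dk}
-\partial_\kappa|\rho\omega-\kappa e_n|&=\nu_n\in[1-4\theta^2,1],\\
\label{e:dr}
\partial_\rho|\rho\omega-\kappa e_n|&\geq\frac{\rho-\kappa}{\rho+\kappa}\geq\frac12.
\end{align}

\emph{Choosing the digits.} For $x\in B$ we define radii $s_j$ and shifts $\kappa_j\in K_j$, for $k\leq j\leq l$, so as to maintain
\begin{equation}\label{e:res}
0\leq r_j<2^{-j},\qquad\text{where } r_j=|x-\kappa_je_n|-s_j.
\end{equation}
This holds for $j=k$ with $s_k=\tau$ and $\kappa_k=0$. Suppose that it holds for $j-1$. There are three cases.
\begin{itemize}
\item If $r_{j-1}<2^{-j}$, we change nothing.
\item If $r_{j-1}\geq2^{-j}$ and $j\notin D$, we add $2^{-j}$ to the radius.
\item If $r_{j-1}\geq2^{-j}$ and $j\in D$, we add $2^{-j}$ to the shift.
\end{itemize}
In the first two cases \eqref{e:res} is immediate. In the third, \eqref{e:dk} gives
\begin{equation*}
0\leq r_{j-1}-2^{-j}\leq r_j\leq r_{j-1}-(1-4\theta^2)2^{-j}.
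\end{equation*}
So \eqref{e:res} holds unless
\begin{equation}\label{e:discard}
j\in D\quad\text{and}\quad(2-4\theta^2)2^{-j}\leq r_{j-1}<2\cdot2^{-j}.
\end{equation}
If \eqref{e:discard} occurs, we discard $x$. Let $G$ be the set of points that are never discarded, and put $s(x)=s_l$. The level sets of $s$ are semialgebraic.

\emph{The measure of $G$.} Fix $\omega$ and $j\in D$. The pair $(s_{j-1},\kappa_{j-1})$ takes at most $2^{j-1-k}$ values. For each value, \eqref{e:dr} shows that \eqref{e:discard} confines $\rho$ to an interval of length at most $8\theta^22^{-j}$. So the total length discarded from the ray through $\omega$ is at most
\begin{equation*}
\#D\cdot4\theta^22^{-k}\leq\tfrac14\,2^{-k},
\end{equation*}
by \eqref{e:theta}. The Jacobian $\rho^{n-1}$ varies by a factor of at most two on $B$. Hence $|B\setminus G|\leq\frac12|B|$.

\emph{The lower bound.} Fix $x\in G$ and $j$, write $s=s(x)$, and define $\nu$ using $\kappa=\kappa_j$. The point $z=x-s\nu$ lies on the sphere of radius $s$ about $x$. Since $0\leq s-s_j<2^{-j}$, it follows from \eqref{e:res} that $|z-\kappa_je_n|<2^{-j}$. Let $y$ be a point of the same sphere with $|y-z|\leq2^{-j}/\theta$. As $2^{-j}\leq\theta^2$,
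\begin{equation*}
|(y-z)\cdot\nu|=\frac{|y-z|^2}{2s}\leq2^{-j}.
\end{equation*}
Together with $|\nu-e_n|\leq3\theta$, this gives $|y_n-z_n|\leq4\cdot2^{-j}$. Also $|y'|<2^{-j}+2^{-j}/\theta$. Therefore $y\in F_j$. These points $y$ form a cap of normalized measure $\simeq(2^{-j}/\theta)^{n-1}$, which proves \eqref{e:basic}.
\end{proof}

\section{The Cantor Sets}\label{s:cantor}

\begin{proof}[Proof of Theorem~\ref{t:cantor}]
Let $J$ be a large integer. Apply Lemma~\ref{l:basic} with $n=2$ and
\begin{equation*}
\tau=1,\qquad k=k_2,\qquad l=2J,\qquad D=D_\beta\cap(k,l],\qquad\theta=(32J)^{-1/2}.
\end{equation*}
Then \eqref{e:theta} holds, $R\subset E_\beta$, and $2^{-J}\leq\theta^2$. Set
\begin{equation*}
f=\sum_{J<j\leq2J}2^j\,\mathbf 1_{F_j}.
\end{equation*}
By \eqref{e:basic}, we have $M_{E_\beta}f\gtrsim J/\theta$ on $G$. Since $|G|\simeq\theta$,
\begin{equation}\label{e:lower}
\|M_{E_\beta}f\|_{p,\infty}\gtrsim J\,\theta^{\frac1p-1}.
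\end{equation}

On the other hand $\#K_j\lesssim2^{(1-\beta)j}$, so \eqref{e:sizes} gives $|F_j|\lesssim2^{-jp}/\theta$. For $i\in\mathbb Z$, the set $\{f>2^i\}$ is covered by those $F_j$ with $j\geq i$ and $J<j\leq2J$. It is thus empty for $i>2J$, and otherwise
\begin{equation*}
2^i\,|\{f>2^i\}|^{1/p}\lesssim\theta^{-1/p}\min\{1,2^{i-J}\}.
\end{equation*}
Taking the $\ell^q$ norm in $i$, we get $\|f\|_{p,q}\lesssim J^{1/q}\theta^{-1/p}$. With \eqref{e:lower}, this shows
\begin{equation*}
\frac{\|M_{E_\beta}f\|_{p,\infty}}{\|f\|_{p,q}}\gtrsim J^{1-\frac1q}\,\theta^{\frac2p-1}\simeq J^{\frac32-\frac1p-\frac1q}.
\end{equation*}
Let $J\to\infty$.
\end{proof}

\section{The Critical Exponent}\label{s:critical}

We prove both parts of Theorem~\ref{t:main} together. For $j\geq1$, set
\begin{equation*}
\Phi_j=
\begin{cases}
2^{(p-1)j}\,j^{-\frac{3p-4}2}, & n=2,\\
2^j\,j^{-\frac12}, & n=3,
\end{cases}
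\qquad\lambda_j=2^{-j}\Phi_j,\qquad m(j)=\lceil\log_2(1/\lambda_j)\rceil.
\end{equation*}
Our set must satisfy $N(E,2^{-j})\lesssim\Phi_j$. The sequence $\lambda_j$ decreases to zero, and $\Phi_{j+1}/\Phi_j$ tends to a limit larger than one. Hence, for large $j$,
\begin{equation}\label{e:m}
m(j)\leq j,\qquad m(j)-m(j-1)\in\{0,1\}.
\end{equation}
For a large integer $J$, let $\mathcal J=\{j:J<m(j)\leq2J\}$. The exponents in the theorem are chosen so that
\begin{equation}\label{e:W}
W:=\sum_{j\in\mathcal J}\Phi_j^{p'-1}2^{-j(n-1)}\simeq J^{(n-1)(p'-2)/2}.
\end{equation}
Indeed, for $n=2$ the summand is $j^{p'/2-2}$, and $\mathcal J$ consists of $\simeq J$ integers of size $\simeq J$. For $n=3$ the summand is $1/j$, and $\mathcal J=\{j:4^J<j\leq16^J\}$.

\smallskip

We work with the dual form of the inequality. Let $X=(0,1)^n$. A \emph{radius function} is a map $t:X\to[1,2)$ with finitely many values and semialgebraic level sets. Associate to it the bounded, compactly supported function
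\begin{equation*}
u_t=\sum_\tau A_\tau\mathbf 1_{\{t=\tau\}},\qquad\text{so that}\quad\int f\,u_t=\int_XA_{t(x)}f(x)\,dx.
\end{equation*}
Put $I(t)=\|u_t\|_{p'}^{p'}$. We have $\int_XM_Ef\leq p'\|M_Ef\|_{p,\infty}$. So if $t$ takes its values in $E$, then
\begin{equation}\label{e:dual}
I(t)^{1/p'}\leq p'\,\|M_E:L^p\to L^{p,\infty}\|.
\end{equation}

Let $C_0=3+\sup_j\Phi_j^{-1}$. Call a finite set $E\subset[1,2)$ \emph{thin} if
\begin{equation*}
[E]:=\sup_{j\geq1}\frac{|E+[0,2^{-j}]|}{\lambda_j}<C_0.
\end{equation*}
The set $\{1\}$ is thin. The main step is the following lemma. It treats one radius at a time, because the new radii placed near that one radius use up the whole covering allowance at their scales.

\begin{lemma}\label{l:step}
There is $c=c(n,p)>0$ with this property. Let $E$ be thin, and let $t$ be a radius function with values in $E$. Let $\tau\in E$ and $\Omega=\{t=\tau\}$. Then there are a thin set $\widetilde E\supset E$, and a radius function $\tilde t$ with values in $\widetilde E$, such that $\tilde t=t$ off $\Omega$ and
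\begin{equation*}
I(\tilde t)\geq I(t)+c\,|\Omega|.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $|\Omega|>0$. For large $J$, apply Lemma~\ref{l:basic} with the given $\tau$, and
\begin{equation*}
k=J,\quad l=\max\mathcal J,\quad D=\{j\in\mathcal J:m(j)>m(j-1)\},\quad\theta=(16J)^{-1/2}.
\end{equation*}
By \eqref{e:m}, we have $\mathcal J\subset(J,l]$ and
\begin{equation}\label{e:count}
\#(D\cap[1,j])=\max\{m(j)-J,\,0\},\qquad J\leq j\leq l.
\end{equation}
In particular $\#D=J$, so \eqref{e:theta} holds. Since $2^{-J}\leq\theta^2$, the bound \eqref{e:basic} is available for all $j\in\mathcal J$. We will take $\widetilde E=E\cup R$, with $J$ sufficiently large.

\smallskip
\emph{Step 1. The set $E\cup R$ is thin for large $J$.}
It lies in $[1,2)$, as $R\subset[\tau,\tau+2^{-J})$. For $J\leq j\leq l$, it follows from \eqref{e:count} that $R$ is covered by at most $2^{j-m(j)}\leq\Phi_j$ intervals of length $2^{-j}$. For $j>l$ we have $\#R\leq\Phi_l\leq\Phi_j$. Hence
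\begin{equation*}
|(E\cup R)+[0,2^{-j}]|\leq\lambda_j\,(2+\#E/\Phi_J),\qquad j\geq J.
\end{equation*}
For $j<J$, we use $\tau\in E$. Adjoining $R$ increases the measure of $E+[0,2^{-j}]$ by at most $2^{-J}\leq\lambda_j/\Phi_J$. Therefore
\begin{equation*}
[E\cup R]\leq\max\bigl\{[E]+1/\Phi_J,\ 2+\#E/\Phi_J\bigr\},
\end{equation*}
which is less than $C_0$ for large $J$.

\smallskip
\emph{Step 2. The contribution of one shell.}
Let $v=\sum_{r\in R}A_r\mathbf 1_{\{s=r\}}$, where $s:G\to R$ is the function from Lemma~\ref{l:basic}, and let $Z=\bigcup_{j\in\mathcal J}F_j$. We claim that
\begin{equation}\label{e:one}
\int_Zv^{p'}\gtrsim|B|,\qquad|Z|\lesssim J^{n-1}2^{-J}|B|.
\end{equation}
For $j\in\mathcal J$ we have $\#K_j=2^{m(j)-J}\leq2^{1+j-J}/\Phi_j$. So \eqref{e:sizes} gives
\begin{equation}\label{e:Fj}
|F_j|\lesssim\theta^{2(1-n)}\,|B|\,\Phi_j^{-1}2^{-j(n-1)}.
\end{equation}
Summing over $j\in\mathcal J$ proves the second claim. For the first, test $v$ against
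\begin{equation*}
f=\sum_{j\in\mathcal J}\Phi_j^{p'-1}\mathbf 1_{F_j}.
\end{equation*}
By \eqref{e:basic},
\begin{equation*}
\int f\,v=\int_GA_{s(x)}f(x)\,dx\gtrsim\theta^{1-n}\,W\,|B|.
\end{equation*}
The coefficients of $f$ grow geometrically, so at each point $f$ is comparable to its largest term. By \eqref{e:Fj},
\begin{equation*}
\|f\|_p^p\lesssim\sum_{j\in\mathcal J}\Phi_j^{p'}|F_j|\lesssim\theta^{2(1-n)}\,W\,|B|.
\end{equation*}
H\"older's inequality and \eqref{e:W} now give
\begin{equation*}
\int_Zv^{p'}\geq\frac{(\int f\,v)^{p'}}{(\|f\|_p^p)^{p'-1}}\gtrsim\theta^{(n-1)(p'-2)}\,W\,|B|\simeq|B|.
\end{equation*}

\smallskip
\emph{Step 3. Packing shells into $\Omega$.}
For $x\in B$ and $h\geq0$, we have $|x+he_n|\geq|x|+h/2$. So the translates
\begin{equation*}
B+i\,2^{1-J}e_n,\qquad i\in\mathbb Z,\quad0\leq i\leq\theta2^J,
\end{equation*}
are pairwise disjoint. They lie in a cube of side length $C\theta$, and by \eqref{e:sizes} they fill a fixed fraction of it. The set $\Omega$ is semialgebraic, so its boundary has measure zero. For large $J$, it therefore contains disjoint cubes of side length $C\theta$ with total measure at least $\frac12|\Omega|$. We obtain pairwise disjoint translates $B+a\subset\Omega$, indexed by a finite set $\mathcal A$, with
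\begin{equation}\label{e:pack}
\#\mathcal A\cdot|B|\simeq|\Omega|.
\end{equation}
The constants here depend only on $n$.

Define $t_J(x)=s(x-a)$ for $x\in G+a$, $a\in\mathcal A$, and $t_J(x)=t(x)$ at all other points of $X$. This is a radius function with values in $E\cup R$. It agrees with $t$ off $\Omega$, and $|t_J-t|\leq2^{-J}$ everywhere. Moreover $u_{t_J}\geq\sum_{a\in\mathcal A}v(\cdot-a)$, and all the terms are nonnegative. Put $Y_J=\bigcup_{a\in\mathcal A}(Z+a)$. By \eqref{e:one} and \eqref{e:pack}, there is $c=c(n,p)>0$ with
\begin{equation}\label{e:new}
\int_{Y_J}u_{t_J}^{p'}\geq\#\mathcal A\int_Zv^{p'}\geq2c\,|\Omega|,\qquad\text{and}\qquad\lim_{J\to\infty}|Y_J|=0.
\end{equation}

\smallskip
\emph{Step 4. The earlier contribution is retained.}
If $I(t_J)$ is unbounded as $J\to\infty$, the lemma follows. So assume that it is bounded. Let $\phi\geq0$ be continuous with compact support. Since $t_J\to t$ uniformly, we have $\int\phi\,u_{t_J}\to\int\phi\,u_t$. Also,
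\begin{equation*}
\int_{Y_J}\phi\,u_{t_J}\leq\|\phi\|_\infty\,|Y_J|^{1/p}\,I(t_J)^{1/p'}\longrightarrow0.
\end{equation*}
It follows that
\begin{equation*}
\int\phi\,u_t\leq\|\phi\|_p\,\liminf_{J\to\infty}\|u_{t_J}\mathbf 1_{\mathbb R^n\setminus Y_J}\|_{p'}.
\end{equation*}
Taking the supremum over $\phi$ with $\|\phi\|_p=1$, we get $\liminf_J\int_{\mathbb R^n\setminus Y_J}u_{t_J}^{p'}\geq I(t)$. Add this to \eqref{e:new} to see that
\begin{equation*}
\liminf_{J\to\infty}I(t_J)\geq I(t)+2c\,|\Omega|.
\end{equation*}
So $\tilde t=t_J$ has the required properties once $J$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Start with $E^{(0)}=\{1\}$ and $t^{(0)}\equiv1$. Suppose that $t^{(i)}$ is a radius function with values in a thin set $E^{(i)}$. Apply Lemma~\ref{l:step} to each value of $t^{(i)}$ in turn. When we reach a value $\tau$, the current radius function still equals $\tau$ on $\{t^{(i)}=\tau\}$. These sets partition $X$, which has measure one. So we arrive at a thin set $E^{(i+1)}\supset E^{(i)}$, and a radius function $t^{(i+1)}$ with values in it, such that
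\begin{equation*}
I(t^{(i+1)})\geq I(t^{(i)})+c.
\end{equation*}
By \eqref{e:dual},
\begin{equation}\label{e:grow}
\|M_{E^{(i)}}:L^p\to L^{p,\infty}\|\gtrsim i^{1/p'}.
\end{equation}
Let $E$ be the closure of $\bigcup_iE^{(i)}$. Then $M_E$ is not of weak type $(p,p)$. A $2^{-j}$-separated subset of a thin set has at most $C_0\Phi_j$ points. The same is then true of the increasing union, and so $N(E,2^{-j})\lesssim\Phi_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:div}]
Let $r_k$ enumerate $\bigcup_{i\geq1}2^{-i}E^{(i)}$ in decreasing order. The covering condition holds since each $E^{(i)}$ is thin.

We use Stein's maximal principle \cite{S61}: if $1\leq p\leq2$, the $T_k$ are bounded translation invariant operators on $L^p(\mathbb T^n)$, and for every $g\in L^p(\mathbb T^n)$ the function $\limsup_k|T_kg|$ is finite on a set of positive measure, then $\sup_k|T_k\,\cdot\,|$ is of weak type $(p,p)$.

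Suppose that $\sup_k|A_{r_k}\cdot|$ were of weak type $(p,p)$ on $\mathbb T^n$. Fix $i_0$ and a continuous, compactly supported $h$ on $\mathbb R^n$. Apply the inequality to the periodization of $h(2^i\cdot)$, with $i\geq i_0$ large. After rescaling, this bounds $M_{E^{(i_0)}}h$ with a constant independent of $i_0$ and $h$, contrary to \eqref{e:grow}. Hence there is a periodic $g\in L^p(\mathbb T^n)$ with $\limsup_k|A_{r_k}g|=\infty$ almost everywhere. Take $f(x)=|g(x)|e^{-|x|}$.
\end{proof}

\section{Further Remarks}

\subsection{The Power of the Logarithm}
The standard frequency localized estimates limit how far Theorem~\ref{t:main} can be strengthened. We include the short argument.

\begin{proposition}\label{p:suff}
Let $1<p\leq\frac n{n-1}$, with $p<2$. If $N(E,\delta)\lesssim\delta^{-(n-1)(p-1)}(\log\frac1\delta)^{-a}$ for some $a>p-1$, then $M_E$ is of weak type $(p,p)$.
\end{proposition}

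\begin{proof}
Let $\Psi_j=2^{j(n-1)(p-1)}(1+j)^{-a}$, and let $P_j$, $j\geq0$, be inhomogeneous Littlewood--Paley projections. The operator $M_EP_j$ has norm $\lesssim N(E,2^{-j-1})$ on $L^1$, and norm $\lesssim N(E,2^{-j-1})^{1/2}2^{-j(n-1)/2}$ on $L^2$; see \cite{SWW1,AHRS}.

Let $X$ be any set of finite measure, let $t:X\to E$ be measurable with finitely many values, and define $u=u_t$ as in \S\ref{s:critical}. By duality,
\begin{equation*}
\|P_ju\|_\infty\lesssim\Psi_j,\qquad\|P_ju\|_2^2\lesssim\Psi_j2^{-j(n-1)}|X|.
\end{equation*}
Use the first bound for $j\leq k$ and the second for $j>k$. For a large constant $C$, this gives $|\{u>C\Psi_k\}|\lesssim\Psi_k^{-1}2^{-k(n-1)}|X|$. Since also $\|u\|_1=|X|$,
\begin{equation*}
\|u\|_{p'}^{p'}\lesssim|X|\sum_{k\geq0}\Psi_k^{p'-1}2^{-k(n-1)}=|X|\sum_{k\geq0}(1+k)^{-\frac a{p-1}}\lesssim|X|.
\end{equation*}
Thus $\int_XM_Ef\lesssim|X|^{1/p'}\|f\|_p$ for every such $X$, which is the weak type inequality.
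\end{proof}

So the power $\frac12$ in part (2) of Theorem~\ref{t:main} is best possible. In part (1), the gap between $\frac{3p-4}2$ and $p-1$ closes as $p\to2$.

\subsection{The Remaining Range and Buffon's Needle}
For $p<\frac{2n}{n+1}$, the gain \eqref{e:gain} tends to zero with $\theta$, and our method gives no counterexample. A positive answer to Problem~\ref{q} would, however, give upper bounds for projections of Cantor sets.

Let $S,T\subset\{0,\dots,b-1\}$ have at least two elements each, with $\#S\cdot\#T=b$. Let $C_S$ and $C_T$ be the sets of numbers in $[0,1]$ with a base $b$ expansion whose digits lie in $S$ and $T$, respectively.

\begin{proposition}\label{p:favard}
Let $E=1+C_S$, $\beta=\log_b\#S$ and $p=1+\frac\beta{n-1}$. If $M_E$ is of weak type $(p,p)$ on $\mathbb R^n$, then, with a constant independent of $J\geq1$,
\begin{equation*}
\int_{-1}^1\bigl|C_S+\lambda C_T+[0,b^{-J}]\bigr|\,d\lambda\lesssim J^{-\beta/(n-1)}.
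\end{equation*}
\end{proposition}

\begin{proof}
We may take $J$ large. Let $K=2b^{-J}C_T\,e_n$, and let $U_j$ be the open $Cb^{-j}$-neighborhood of $K$, for a large constant $C$. For $j>J$ we have $|U_j|\lesssim(\#T)^{j-J}b^{-jn}$. Since $\#T=b^{1-\beta}$, the function
\begin{equation*}
f=\sum_{J<j\leq2J}b^{j(n-1)}\mathbf 1_{U_j}
\end{equation*}
satisfies $\|f\|_p^p\lesssim J(\#T)^{-J}$.

For $y\in K$ and $\rho\simeq1$, we have $|\rho\omega-y|=\rho-\omega\cdot y+O(b^{-2J})$. Suppose that
\begin{equation*}
\rho\in E+2\omega_nb^{-J}C_T+[0,b^{-2J}].
\end{equation*}
Then a sphere centered at $\rho\omega$, with radius in $E$, passes within $O(b^{-2J})$ of $K$. Hence $M_Ef(\rho\omega)\gtrsim J$. The set of such $\rho$ is a union of $(\#S)^J$ boundedly overlapping translates of $b^{-J}(C_S+2\omega_nC_T+[0,b^{-J}])$. Integrating over $|\omega_n|\leq\frac12$ and using the weak type inequality, we get
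\begin{equation*}
J^p\,(\#T)^{-J}\int_{-1}^1\bigl|C_S+\lambda C_T+[0,b^{-J}]\bigr|\,d\lambda\lesssim J\,(\#T)^{-J}.\qedhere
\end{equation*}
\end{proof}

Exchanging $S$ and $T$ covers the remaining directions. So a positive answer to Problem~\ref{q} in any one dimension $n\geq4$ would show that the Favard length of the $b^{-J}$-neighborhood of $C_S\times C_T$ decays at least like a power of $J$, for all $S$ and $T$. This is known for the four-corner set \cite{NPV}, and under restrictions on the digits \cite{BLV}. We know of no proof in general.

\subsection{Sharpness of the Weighted Estimates}
Let $M_{\mathrm{lac}}f=\sup_{j\in\mathbb Z}|A_{2^j}f|$, and write $\mathbf A_1$ for the Muckenhoupt class. For $r>1$, define $\phi(r)$ by
\begin{equation*}
\frac1{\phi(r)}=\min\Bigl\{1-\frac1{rn},\ n\Bigl(1-\frac1r\Bigr)\Bigr\}.
\end{equation*}
Let $1<r<p<\phi(r)'$. Lacey \cite{L} deduced from his sparse bounds that $M_{\mathrm{lac}}$ is bounded on $L^p(w_1^\alpha w_2^{1-p/r})$ for all $w_1,w_2\in\mathbf A_1$, when $\alpha=1-p/\phi(r)'$. He conjectured that $\alpha$ cannot be increased. This is true, and it follows from the ball and annulus example that he used for the sparse bounds.

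\begin{proposition}
If $\alpha>1-p/\phi(r)'$, there are $w_1,w_2\in\mathbf A_1$ such that $M_{\mathrm{lac}}$ is unbounded on $L^p(w_1^\alpha w_2^{1-p/r})$.
\end{proposition}

\begin{proof}
For $0<\gamma<1$, the weights $v_1=|x|^{-n\gamma}$ and $v_2=\bigl||x|-1\bigr|^{-\gamma}$ belong to $\mathbf A_1$. For small $\delta$, let $U=\{|x|<\delta\}$ and $V=\{\bigl||x|-1\bigr|<\delta\}$. Then $M_{\mathrm{lac}}\mathbf 1_V\geq1$ on $U$, and $M_{\mathrm{lac}}\mathbf 1_{2U}\gtrsim\delta^{n-1}$ on $V$. Boundedness for $(w_1,w_2)=(v_1,v_2)$ and for $(w_1,w_2)=(v_2,v_1)$ therefore gives, respectively,
\begin{equation*}
\delta^{n-n\gamma\alpha}\lesssim\delta^{1+\gamma(\frac pr-1)},\qquad
\delta^{(n-1)p+1-\gamma\alpha}\lesssim\delta^{n+n\gamma(\frac pr-1)},
\end{equation*}
with constants independent of $\delta$. Suppose that both hold for every $\gamma<1$. Let $\delta\to0$, and then $\gamma\to1$, to obtain
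\begin{equation*}
\alpha\leq\min\Bigl\{1-\frac p{rn},\ 1-p+np\Bigl(1-\frac1r\Bigr)\Bigr\}=1-\frac p{\phi(r)'}.\qedhere
\end{equation*}
\end{proof}

\subsection{Other Questions}
\textbf{1.} We do not know whether the sets $E_\beta$ themselves fail the weak type inequality in the plane at $\beta=\frac13$. The sets constructed in \S\ref{s:critical} are far from self-similar.

\smallskip
\textbf{2.} Theorem~\ref{t:cantor} uses the existence of a complementary set of digits. The middle-third Cantor set has none, and our argument does not apply to it.

\begin{thebibliography}{99}

\bibitem{AHRS} T.~C. Anderson, K. Hughes, J. Roos and A. Seeger, \emph{$L^p\to L^q$ bounds for spherical maximal operators}, Math. Z. \textbf{297} (2021), 1057--1074.

\bibitem{BV} M. Bateman and A. Volberg, \emph{An estimate from below for the Buffon needle probability of the four-corner Cantor set}, Math. Res. Lett. \textbf{17} (2010), 959--967.

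\bibitem{BLV} M. Bond, I. {\L}aba and A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. \textbf{136} (2014), 357--391.

\bibitem{B85} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

\bibitem{B86} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{FLLRS} M. Fraccaroli, J. Lee, N. Lei, J. Roos and A. Seeger, \emph{Endpoint power weight inequalities for spherical maximal functions}, arXiv:2610.18316.

\bibitem{K} R. Kenyon, \emph{Projecting the one-dimensional Sierpinski gasket}, Israel J. Math. \textbf{97} (1997), 221--238.

\bibitem{L} M.~T. Lacey, \emph{Sparse bounds for spherical maximal functions}, J. Anal. Math. \textbf{139} (2019), 613--635; arXiv:1702.08594.

\bibitem{NPV} F. Nazarov, Y. Peres and A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz \textbf{22} (2010), 82--97.

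\bibitem{RS} J. Roos and A. Seeger, \emph{Problems on spherical maximal functions}, arXiv:2511.11283.

\bibitem{STW} A. Seeger, T. Tao and J. Wright, \emph{Endpoint mapping properties of spherical maximal operators}, J. Inst. Math. Jussieu \textbf{2} (2003), 109--144.

\bibitem{SWW1} A. Seeger, S. Wainger and J. Wright, \emph{Pointwise convergence of spherical means}, Math. Proc. Cambridge Philos. Soc. \textbf{118} (1995), 115--124.

\bibitem{SWW2} A. Seeger, S. Wainger and J. Wright, \emph{Spherical maximal operators on radial functions}, Math. Nachr. \textbf{187} (1997), 241--265.

\bibitem{S61} E.~M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. (2) \textbf{74} (1961), 140--170.

\bibitem{S76} E.~M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\end{thebibliography}

\end{document}
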